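# Shock formation in decelerating cosmologies: Instability of flat FLRW

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Einstein–Euler equations on $\mathbb T^3$ with $p=K\rho$, $0<K<1$, and no cosmological constant. We prove that every inhomogeneous plane-symmetric solution forms a shock in the expanding direction, whatever the size of its data, and we bound the shock time from both sides. It follows that the flat FLRW solution is future unstable for every such $K$: arbitrarily small smooth perturbations have geodesically incomplete developments. The same argument shows that the known stability threshold for fluids on power-law backgrounds is sharp.

## 1. Introduction

A self-gravitating perfect fluid with a linear equation of state obeys
$$
\operatorname{Ric}(g)-\tfrac12\operatorname{Scal}(g)\,g=T,\qquad T=(\rho+p)\,u\otimes u+p\,g,\qquad p=K\rho .\tag{1.1}
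$$
Here $\rho$ is the energy density, $u$ the four-velocity, and $\sqrt K$ the speed of sound. The basic solution is the flat Friedmann–Lemaître–Robertson–Walker (FLRW) spacetime, with scale factor $t^{2/(3+3K)}$. For $K=1/3$ it is the standard model of the radiation era. We ask whether its future is stable.

### 1.1. Motivation

Sound waves steepen, while cosmic expansion stretches them. With a positive cosmological constant and $K\le 1/3$, expansion wins and FLRW is future stable [21, 23, 15]. Without one, the expansion decelerates, and arbitrarily small perturbations are expected to form shocks. Pen and Turok [19] argued this on physical grounds for radiation, and Marshall [17] observed it numerically across the range of sound speeds. To our knowledge, it has not been proved for the coupled system (1.1) for any $K\in(0,1)$.

Small perturbations break only after the universe has expanded by a large factor, so gravity cannot be discarded as a lower-order term. We handle it with the method that Anderson, Chaturvedi, and Graham [2], following Christodoulou [6], use for large solutions of one-dimensional conservation laws. One takes an eikonal function as a coordinate and multiplies the singular derivative by the inverse foliation density, which removes its Riccati term. For a suitable derivative of the density, we find that this removes the linear terms as well. What remains is integrable over the entire future.

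### 1.2. Setup

We make the following assumptions.

**(H1)** $0<K<1$ and $\rho>0$.

**(H2)** The solution is plane symmetric and written in areal time. That is,
$$
g=H^{-2}(-ds^2+\alpha^2dx^2)+e^{2s}(dx_2^2+dx_3^2),\qquad u=H(\cosh\beta\,\partial_s+\alpha^{-1}\sinh\beta\,\partial_x),\tag{1.2}
$$
where $H>0$, $\alpha>0$, $\beta$, and $\rho$ depend only on $s$ and $x\in\mathbb T=\mathbb R/\mathbb Z$.

**(H3)** The data are smooth, are posed on $\{s=0\}$, and satisfy the Einstein constraints.

Thus $e^s$ is the transverse scale factor and $H$ is its Hubble rate. We set $\Omega=\rho/H^2$. The data are *homogeneous* if $\Omega$ is constant and $\beta=0$ at $s=0$. FLRW is the case $\Omega=3$.

### 1.3. Main results

Our first two results are stated informally here, and precisely in Section 4.

**Theorem 1.1.** *Assume (H1)–(H3). The solution is smooth for all $s\ge0$ if and only if its data are homogeneous. Otherwise a shock forms in finite time, and the maximal globally hyperbolic development (MGHD) is future timelike geodesically incomplete.*

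**Theorem 1.2.** *Flat FLRW is future unstable for every $K\in(0,1)$. A density perturbation with any fixed nonconstant plane profile and small amplitude $\epsilon$ forms a shock when the scale factor is comparable to $\epsilon^{-1/(3K)}$.*

The third result concerns a fluid on a prescribed spacetime.

**Theorem 1.3.** *Let $0<\sigma<1$, $0<K<1$, and $K\ge1-\frac{2}{3\sigma}$. Consider the relativistic Euler equations with $p=K\rho$ on $[1,\infty)\times\mathbb T^3$, with metric $-dt^2+t^{2\sigma}(dx^2+dx_2^2+dx_3^2)$. If the fluid starts at rest and its density is a smooth, positive, nonconstant function of $x$, then it forms a shock in finite time.*

We do not claim that generic perturbations without symmetry form shocks. Nor do we continue solutions past the shock.

### 1.4. Related works

**1.4.1. Fluids on expanding backgrounds.** Speck [24] proved that radiation fluids form shocks from small data when the reciprocal of the scale factor is not integrable. Fajman, Maliborski, Ofner, Oliynyk, and Wyatt [7, 8] proved stability on the backgrounds of Theorem 1.3 when $K<1-\frac2{3\sigma}$. They gave numerical evidence that this condition is sharp, and proved instability results for dust and radiation. Theorem 1.3 proves sharpness for all $K\in(0,1)$, including on the critical line.

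**1.4.2. Self-gravitating matter.** The closest earlier theorem is due to Rendall and Ståhl [20]. They proved breakdown in plane symmetry for many equations of state and a large class of data with steep gradients. Their result does not reach small smooth perturbations of FLRW. Weak solutions with shocks were constructed in [3, 14]. For massless collisionless matter, Taylor [25] proved that flat FLRW on $\mathbb R^3$ is stable in spherical symmetry.

**1.4.3. Shock formation.** Theorem 1.1 is a gravitational counterpart of the theorem of Lax [13] for $2\times2$ systems. The use of the density of characteristics goes back to Keller and Ting [12] and John [11]. Riccati equations with lower-order terms appear in [5, 20]. For recent work on Euler shocks without gravity, see [1, 10].

Two further ingredients have precedents. Our variation bound is modeled on the bounds for $\log\rho$ found by Nishida [18] and Smoller and Temple [22] in flat spacetime. Monotone energies in areal time are used in [4, 14].

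### 1.5. Organization

Section 2 sketches the argument, Section 3 reduces the equations, and Section 4 states the main theorem. We derive the central identities in Section 5 and the a priori estimates in Section 6. Section 7 proves Theorems 1.1 and 1.2, apart from incompleteness, which is in Appendix A. Section 8 proves Theorem 1.3.

## 2. Proof overview

### 2.1. Independent variables

Each family of sound characteristics has a tangent field $L_\pm$, an eikonal function $\xi_\pm$, and an inverse foliation density $\mu_\pm$. A shock is a zero of $\mu_\pm$. We study each family in its own coordinates $(s,\xi_\pm)$.

### 2.2. Dependent variables

We differentiate
$$
\zeta=\frac{\log\rho}{1+K}+\frac{2s}{1-K}
$$
along one family and transport the result, $Q_\pm$, along the other. For this particular coefficient of $s$,
$$
L_\pm(\mu_\pm Q_\pm)=\frac{1+3K}{2}\Big(\Omega-\frac2{1-K}\Big)\mu_\pm .
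$$
The right side contains no derivative of the fluid variables, and an energy identity shows that it is integrable in spacetime. This bounds the variation of the fluid uniformly in time, for data of any size.

### 2.3. Growth of compression

Near FLRW, a sound wave has amplitude proportional to $e^{(3K-1)s/2}$. Its wavelength in Hubble units is proportional to $e^{-(1+3K)s/2}$, so its slope grows like $e^{3Ks}$. To make this rigorous at large amplitude, we subtract the homogeneous solution from the Riccati equation and use periodicity to bound the errors by the largest compression $Y$. The result is $Y'\approx3KY+cY^2$ with $c>0$, which blows up from every positive initial value.

## 3. Reduced structure and geometry

We use the abbreviations
$$
k=\sqrt K,\qquad m=\frac{1-K}2,\qquad b=\frac{1+3K}2,\qquad q=2-m\Omega,\qquad D=\alpha^{-1}\partial_x .
$$
Note that $b=m+2K=2-3m$. We write $\oint$ for integration over $\mathbb T$, and
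$$
\operatorname{div}(f_0\partial_s+f_1D)=\alpha^{-1}\big[\partial_s(\alpha f_0)+\partial_xf_1\big]
$$
for the divergence with respect to $\alpha\,ds\,dx$.

### 3.1. The reduced system

In units of $H^2$, the energy density, momentum density, and longitudinal stress are
$$
E=\Omega(\cosh^2\beta+K\sinh^2\beta),\quad J=(1+K)\Omega\cosh\beta\sinh\beta,\quad S=\Omega(\sinh^2\beta+K\cosh^2\beta).
$$
They satisfy $E-S=2m\Omega$, $|J|\le E$, and $E/\Omega=1+(1+K)\sinh^2\beta$.

**Lemma 3.1.** *Solutions of (1.1) of the form (1.2) correspond to solutions of*
$$
\partial_s(\alpha E)+\partial_xJ=-b\,\alpha\Omega,\qquad \partial_s(\alpha J)+\partial_xS=0,\qquad\partial_s\alpha=-q\alpha\tag{3.1}
$$
*with $\oint\alpha J\,dx=0$. The function $H$ is determined up to a constant factor by*
$$
\partial_s\log H=-\tfrac12(S+3),\qquad D\log H=\tfrac12J.\tag{3.2}
$$

*Proof.* In the frame $(H\partial_s,HD)$, the $00$, $11$, and $01$ components of (1.1) are
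$$
1+2\partial_s\log(\alpha/H)=E,\qquad-3-2\partial_s\log H=S,\qquad2D\log H=J.
$$
These are equivalent to (3.2) and the last equation of (3.1). The equations $\nabla^\nu T_{\nu\lambda}=0$ read
$$
\begin{aligned}
\partial_sE+DJ+(E+S)\,\partial_s\log\alpha+(E-S)\,\partial_s\log H+2(E+K\Omega)&=0,\\
\partial_sJ+DS+2J(\partial_s\log\alpha+1)-(E-S)\,D\log H&=0.
\end{aligned}
$$
Substituting for the derivatives of $\alpha$ and $H$ gives the first two equations of (3.1). Periodicity of $H$ gives $\oint\alpha J\,dx=0$.

Conversely, the second equation of (3.1) is the integrability condition for (3.2), and it propagates $\oint\alpha J\,dx=0$. So $H$ exists and all the equations above hold. By symmetry, the difference of the two sides of the Einstein equation is then $\Xi\,e^{2s}(dx_2^2+dx_3^2)$ for a function $\Xi$. Its divergence is $-2\Xi\,ds$, so the Bianchi identity gives $\Xi=0$. ∎

Since $\oint\alpha J\,dx=0$,
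$$
\beta(s,\cdot)\text{ has a zero for every }s.\tag{3.3}
$$

### 3.2. Riemann invariants

Define the fluid frame and the sound directions by
$$
U=\cosh\beta\,\partial_s+\sinh\beta\,D,\qquad N=\sinh\beta\,\partial_s+\cosh\beta\,D,\qquad X_\pm=U\pm kN .
$$
Put $V_\pm=\cosh\beta\pm k\sinh\beta>0$ and $L_\pm=V_\pm^{-1}X_\pm$, so that $L_\pm s=1$.

The first two equations of (3.1) can be written as $\partial_sE+DJ=qE-b\Omega$ and $\partial_sJ+DS=qJ$. Combining them with weights $(\cosh\beta,-\sinh\beta)$ and $(-\sinh\beta,\cosh\beta)$ gives
$$
\begin{aligned}
U\log\Omega+(1+K)N\beta&=(q-b)\cosh\beta,\\
KN\log\Omega+(1+K)U\beta&=(Kq+b)\sinh\beta .
\end{aligned}
$$
Equivalently, the Riemann invariants $R_\pm=\frac k{1+K}\log\Omega\pm\beta$ satisfy
$$
L_\pm R_\pm=\frac{k(q-b)\cosh\beta\pm(Kq+b)\sinh\beta}{(1+K)V_\pm}.\tag{3.4}
$$

Together with $\partial_s\log\alpha=-q$, this is a diagonal hyperbolic system for $(R_+,R_-,\log\alpha)$, with coefficients smooth on $\mathbb R^3$. We use the standard local theory [16, Chapter 2]. Smooth periodic data have a unique smooth solution on a maximal interval $[0,s_*)$. If $s_*<\infty$, then the spatial $C^1$ norm of $(R_+,R_-,\log\alpha)$ is unbounded on that interval.

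### 3.3. Eikonal functions

Let $L_\pm\xi_\pm=0$ with $\xi_\pm(0,x)=x$, and set $\mu_\pm=(D\xi_\pm)^{-1}>0$. In the coordinates $(s,\xi_\pm)$, the field $L_\pm$ is the $s$-derivative, and $\alpha\,dx=\mu_\pm\,d\xi_\pm$ on each slice. Therefore
$$
\operatorname{div}(fL_\pm)=\mu_\pm^{-1}L_\pm(\mu_\pm f).\tag{3.5}
$$

## 4. Statement of shock formation

The *compression* at time $s$ is
$$
\kappa(s)=\max_\pm\max_x\,(\mp DR_\pm)\ge0.
$$
By periodicity and (3.3), $\kappa(0)=0$ exactly when the data are homogeneous. We measure the size of the data by
$$
\delta=\Big[\oint\big(\alpha+|\partial_x\beta|+|\partial_x\log\Omega|\big)\,dx+\max_x\big|\log(\Omega/3)\big|\Big]_{s=0}.
$$
The term $\oint\alpha\,dx$ is the length of the circle in Hubble radii. We do not assume that $\delta$ is small.

**Theorem 4.1.** *Assume (H1)–(H3) and $\delta\le\Delta$. If $\kappa(0)=0$, then $s_*=\infty$. If $\kappa(0)>0$, then $s_*<\infty$, and the following hold with $C=C(K,\Delta)$.*

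1. *The shock time satisfies*
$$
e^{-C\delta}\le\frac{1-K}{6K}\,\kappa(0)\,\big(e^{3Ks_*}-1\big)\le e^{C\delta}.\tag{4.1}
$$
2. *For $s<s_*$, the functions $\beta$ and $\log(\Omega/3)$ have supremum norm and spatial variation at most $C\delta$. The functions $\log\alpha$ and $\log H$ are bounded.*
3. *There is a sound characteristic along which $\mu_\pm\asymp s_*-s$ and $-\nabla_\nu u^\nu\asymp(s_*-s)^{-1}$ as $s\nearrow s_*$.*
4. *The MGHD is future timelike geodesically incomplete.*

Now fix an FLRW solution, with constant initial values $H_0$ and $\alpha_0$. For a nonconstant $f\in C^\infty(\mathbb T)$, consider the data
$$
H=H_0,\qquad\alpha=\alpha_0,\qquad\beta=0,\qquad\Omega=3(1+\epsilon f).\tag{4.2}
$$
They satisfy the constraints because $J=0$. Their spatial metric is that of FLRW, and their principal expansion rates are $H_0(1+\frac32\epsilon f)$, $H_0$, and $H_0$. Thus they converge to the FLRW data in $C^\infty$ as $\epsilon\to0$.

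**Corollary 4.2.** *For all small $\epsilon>0$, the data (4.2) form a shock and have an incomplete MGHD. The shock occurs at $e^{s_*}\asymp\epsilon^{-1/(3K)}$, after a proper time $\asymp\epsilon^{-(1+K)/(2K)}$ along the fluid.*

*FLRW on $\mathbb R^3$ also has compactly supported perturbations with incomplete MGHD that are $O(\epsilon)$ in every $C^j$ norm. Their supports grow as $\epsilon\to0$.*

## 5. The renormalized system

### 5.1. Two exact identities

Let $n=\rho^{1/(1+K)}$, so that $\zeta=\log n+s/m$. Define
$$
Q_\pm=V_\pm\,X_\mp\zeta .
$$

**Proposition 5.1.** *We have*
$$
Q_\pm=\mp DR_\pm+\frac b{2m}-\frac E2\mp\frac{kJ}{1+K},\tag{5.1}
$$
*and*
$$
L_\pm(\mu_\pm Q_\pm)=b\Big(\Omega-\frac1m\Big)\mu_\pm,\qquad L_\pm\log\big(\mu_\pm V_\pm\sqrt\Omega\big)=-1-\frac{mQ_\pm}{V_\pm^2}.\tag{5.2}
$$

*Proof.* The components of the Euler equations along and orthogonal to $u$ say that $nu$ is divergence free and that the one-form $n^Ku^\flat$ is closed. In our notation,
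$$
\operatorname{div}(e^{2s}nH^{-1}U)=0,\qquad\operatorname{div}(n^KH^{-1}N)=0.
$$
Since $1/m-2=K/m$, these can be written with the same function $\varphi=\log H+Ks/m$:
$$
\operatorname{div}U=-U\zeta+U\varphi,\qquad\operatorname{div}N=-KN\zeta+N\varphi.\tag{5.3}
$$
This is the reason for the coefficient $1/m$ in $\zeta$. Direct computation also gives
$$
\operatorname{div}U=N\beta-q\cosh\beta,\qquad\operatorname{div}N=U\beta-q\sinh\beta.\tag{5.4}
$$

For any function $f$, the field $\nabla^\perp f=(\partial_sf)D-(Df)\partial_s$ is divergence free. Since $(U,N)$ is a boost of $(\partial_s,D)$,
$$
(Uf)N-(Nf)U=\nabla^\perp f,\qquad(Uf)U-(Nf)N=(\partial_sf)\partial_s-(Df)D.
$$
Using (5.3), (5.4), and then (3.2), we obtain
$$
\begin{aligned}
(U\zeta)U-K(N\zeta)N&=\nabla^\perp\beta+(q+\partial_s\varphi)\,\partial_s-(D\varphi)D\\
&=\nabla^\perp\beta+\frac b{2m}\partial_s-\frac12(E\partial_s+JD).
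\end{aligned}
$$
Here we used $q+\partial_s\varphi=\frac1m-\frac32-(m\Omega+\frac S2)=\frac b{2m}-\frac E2$. Expanding $Q_\pm L_\pm=(X_\mp\zeta)X_\pm$ now gives
$$
Q_\pm L_\pm=\nabla^\perp(\beta\pm k\zeta)+\frac b{2m}\partial_s-\frac12(E\partial_s+JD).\tag{5.5}
$$
The $\partial_s$ component of (5.5) is (5.1), because $(1+K)D\zeta=D\log\Omega+J$. By (3.1), the divergence of (5.5) is
$$
\operatorname{div}(Q_\pm L_\pm)=\frac b{2m}(m\Omega-2)+\frac b2\Omega=b\Big(\Omega-\frac1m\Big).
$$
With (3.5), this is the first identity in (5.2).

For the second, note that $U\pm kKN=mX_\mp+\frac{1+K}2X_\pm$ and $\frac{1+K}2\zeta-\varphi=s+\frac12\log\Omega$. Hence (5.3) gives
$$
\operatorname{div}X_\pm=-mX_\mp\zeta-X_\pm\big(s+\tfrac12\log\Omega\big).\tag{5.6}
$$
By (3.5), the left side equals $V_\pm L_\pm\log(\mu_\pm V_\pm)$. Dividing by $V_\pm$ completes the proof. ∎

Our renormalized unknowns are $\Phi_\pm=\mu_\pm Q_\pm$ and $M_\pm=\mu_\pm V_\pm\sqrt\Omega$. By (5.2), they solve a linear system along each characteristic:
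$$
L_\pm M_\pm=-M_\pm-A_\pm\Phi_\pm,\qquad L_\pm\Phi_\pm=F_\pm M_\pm,\tag{5.7}
$$
where
$$
A_\pm=\frac{m\sqrt\Omega}{V_\pm},\qquad F_\pm=\frac{b(\Omega-1/m)}{V_\pm\sqrt\Omega}.
$$
The ratio $z_\pm=\Phi_\pm/M_\pm=\Omega^{-1/2}X_\mp\zeta$ therefore satisfies
$$
L_\pm z_\pm=A_\pm z_\pm^2+z_\pm+F_\pm.\tag{5.8}
$$

### 5.2. Subtracting the homogeneous solution

On homogeneous solutions, (5.1) gives $z_\pm=\hat z(\Omega)$, where
$$
\hat z(\Omega)=\frac{b/m-\Omega}{2\sqrt\Omega}.
$$
To avoid creating derivative terms, we evaluate $\hat z$ on a Riemann invariant before subtracting it:
$$
\hat\Omega_\pm=\exp\Big(\frac{1+K}kR_\pm\Big),\qquad y_\pm=z_\pm-\hat z(\hat\Omega_\pm).
$$

**Lemma 5.2.** *There are smooth functions $\Pi_\pm$, $B_\pm$, $P_\pm$ of $(\Omega,\beta)$ such that*
$$
y_\pm=\frac{\mp DR_\pm}{V_\pm\sqrt\Omega}+\Pi_\pm,\qquad L_\pm y_\pm=A_\pm y_\pm^2+B_\pm y_\pm+P_\pm.\tag{5.9}
$$
*They satisfy $\Pi_\pm(\Omega,0)=P_\pm(\Omega,0)=0$ and $B_\pm(3,0)=3K$.*

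*Proof.* When $\beta=0$ we have $\hat\Omega_\pm=E=\Omega$, $J=0$, and $V_\pm=1$. So the claims about $\Pi_\pm$ follow from (5.1).

Write $\hat z$ for $\hat z(\hat\Omega_\pm)$. By (5.8), the second equation in (5.9) holds with
$$
B_\pm=1+2A_\pm\hat z,\qquad P_\pm=A_\pm\hat z^2+\hat z+F_\pm-\hat z'\,L_\pm\hat\Omega_\pm .
$$
By (3.4), $L_\pm\hat\Omega_\pm$ is a smooth function of $(\Omega,\beta)$, equal to $m\Omega(3-\Omega)$ when $\beta=0$. Thus
$$
\sqrt\Omega\,P_\pm(\Omega,0)=\frac m4\Big(\frac bm-\Omega\Big)^2+\frac12\Big(\frac bm-\Omega\Big)+b\Big(\Omega-\frac1m\Big)+\frac14(b+m\Omega)(3-\Omega).
$$
This equals $\frac14(b+3m-2)(\Omega+b/m)=0$. Finally, $B_\pm(3,0)=1+b-3m=3K$. ∎

## 6. Global estimates

In Sections 6 and 7, $C$ and $c$ are positive constants depending only on $K$ and $\Delta$. All estimates hold on $[0,s_*)$, whether or not $s_*$ is finite. Define
$$
\ell=\oint\alpha\,dx,\qquad\mathcal V=\sum_\pm\oint|\partial_xR_\pm|\,dx,\qquad\eta=\max_x|\beta|+\max_x|\log(\Omega/3)|.
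$$
By (3.3) and the definition of $R_\pm$,
$$
\max_x|\beta|+\operatorname{osc}_x\log\Omega\le C\mathcal V.\tag{6.1}
$$

**Proposition 6.1.** *We have*
$$
\ell+\mathcal V+\eta\le C\delta,\qquad\int_0^{s_*}\ell\,ds\le C\delta,\qquad\int_0^{s_*}\eta\,ds\le C\delta+C\int_0^{s_*}\mathcal V\,ds .
$$

*Proof.* **Energy.** Let $\mathcal E=\oint\alpha E\,dx$ and $\mathcal W=\oint\alpha\Omega\,dx$. By (3.1),
$$
\mathcal E'=-b\,\mathcal W,\qquad\ell'=m\mathcal W-2\ell.\tag{6.2}
$$
Hence $(m\mathcal E+b\ell)'=-2b\ell$. These quantities are positive, and $\mathcal E(0)+\ell(0)\le C\delta$. It follows that
$$
\mathcal E+\ell+\int_0^{s_*}(\mathcal W+\ell)\,ds\le C\delta.\tag{6.3}
$$

**Variation.** On each slice, $\oint\alpha|Q_\pm|\,dx=\oint|\Phi_\pm|\,d\xi_\pm$. By (5.1), this is at most $C\delta$ initially. Integrating the first identity in (5.2) in the coordinates $(s,\xi_\pm)$ gives
$$
\oint\alpha|Q_\pm|\,dx\le C\delta+b\int_0^{s_*}\Big(\mathcal W+\frac\ell m\Big)ds\le C\delta .
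$$
Now (5.1), the inequality $|J|\le E$, and (6.3) show that $\mathcal V\le C\delta$. In particular, $|\beta|\le C\delta$.

**The mean density.** Let $\omega=\log(\mathcal E/3\ell)$ and $\theta=\mathcal W/\mathcal E$. Since $E/\Omega=1+(1+K)\sinh^2\beta$, we have $c\le\theta\le1$ and $1-\theta\le C\mathcal V$. By (6.2) and $b+3m=2$,
$$
\omega'=-3m\theta(e^\omega-1)+2(1-\theta).
$$
Initially $|\omega|\le C\delta$, and $\omega$ increases whenever it is negative. So $\omega\ge-C$, and therefore $|\omega|'\le-c|\omega|+C\mathcal V$ almost everywhere. This gives
$$
|\omega|\le C\delta,\qquad\int_0^{s_*}|\omega|\,ds\le C\delta+C\int_0^{s_*}\mathcal V\,ds .
$$
The average $\mathcal E/\ell$ is a value of $E$ on the slice, so (6.1) implies $\eta\le|\omega|+C\mathcal V$. The remaining claims follow. ∎

Thus $(\Omega,\beta)$ stays in a compact set determined by $K$ and $\Delta$. By Lemma 5.2,
$$
|\Pi_\pm|+|P_\pm|\le C|\beta|,\qquad|B_\pm-3K|\le C\eta.\tag{6.4}
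$$
Next we compare the compression with
$$
Y(s)=\max_\pm\max_xy_\pm(s,x).
$$

**Lemma 6.2.** *We have $e^{-C\delta}\kappa\le\sqrt3\,Y\le e^{C\delta}\kappa$ and $\mathcal V\le C\ell Y$.*

*Proof.* Since $\partial_xR_\pm$ has mean zero, $\oint|\partial_xR_\pm|\,dx\le2\ell\kappa$. Hence $\mathcal V\le4\ell\kappa$ and $|\beta|\le C\ell\kappa\le C\delta\kappa$. The upper bound on $Y$ now follows from (5.9), (6.4), and $\eta\le C\delta$.

For the lower bound, let $Y^+=\max(Y,0)$. The same relations give
$$
\mp DR_\pm\le e^{C\delta}\sqrt3\,Y^++C|\beta|.\tag{6.5}
$$
Averaging the two signs yields $-D\beta\le C(Y^++|\beta|)$.

At a point where $\beta<0$, apply Grönwall's inequality starting from the nearest zero of $\beta$ on its left. At a point where $\beta>0$, start from the nearest zero on its right. These zeros exist by (3.3), and in both cases
$$
|\beta|\le(e^{C\ell}-1)Y^+\le C\delta Y^+ .
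$$
Inserting this in (6.5) gives $\kappa\le e^{C\delta}\sqrt3\,Y^+$.

If $Y\le0$, this forces $\kappa=0$ and $\beta=0$, and then (5.9) gives $Y=0$. So $Y^+=Y$. The bound on $\mathcal V$ follows from $\mathcal V\le4\ell\kappa$. ∎

## 7. Proof of the main theorem

If $\kappa(0)=0$, the solution has $\beta=0$ and $\Omega'=m\Omega(3-\Omega)$, and it is global. From now on, assume $\kappa(0)>0$.

### 7.1. A scalar inequality

The function $Y$ is locally Lipschitz. Suppose it is differentiable at $s>0$, and let $y_\pm(s,x)=Y(s)$. Then $Y(\cdot)-y_\pm(\cdot,x)$ has a minimum at $s$, and $\partial_xy_\pm(s,x)=0$. Hence $Y'(s)=L_\pm y_\pm(s,x)$.

By (6.1), (6.4), and Lemma 6.2, $|P_\pm|\le C\ell Y$. So (5.9) gives, almost everywhere,
$$
a_-Y^2+(3K-h)Y\le Y'\le a_+Y^2+(3K+h)Y,\tag{7.1}
$$
where
$$
a_\pm=\sqrt3\,m\,e^{\pm C\delta},\qquad h=C(\eta+\ell)\le C\delta .
$$
In particular, $Y$ stays positive.

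**Lemma 7.1.** *We have $\int_0^{s_*}h\,ds\le C\delta$.*

*Proof.* By (7.1), there is $Y_1=Y_1(K,\Delta)$ such that $Y'\ge cY^2$ wherever $Y\ge Y_1$. The set $\{s<s_*:Y\ge Y_1\}$ is therefore empty or a terminal interval of length at most $(cY_1)^{-1}$.

On this interval we use $\mathcal V\le C\delta$. On its complement, Lemma 6.2 gives $\mathcal V\le C\ell$. By Proposition 6.1, $\int\mathcal V\,ds\le C\delta$, and hence $\int(\eta+\ell)\,ds\le C\delta$. ∎

### 7.2. The shock time

Set $w=1/Y$ and $I(s)=\int_0^sh$. Then (7.1) becomes
$$
\big(e^{3Ks-I}w\big)'\le-a_-e^{3Ks-I},\qquad\big(e^{3Ks+I}w\big)'\ge-a_+e^{3Ks+I}.\tag{7.2}
$$
Since $w>0$, the first inequality and Lemma 7.1 imply
$$
w(0)\ge\sqrt3\,m\,e^{-C\delta}\,\frac{e^{3Ks}-1}{3K}\qquad\text{for all }s<s_*.
$$
Thus $s_*<\infty$. Lemma 6.2 turns this into the upper bound in (4.1).

Part 2 of Theorem 4.1 follows from Proposition 6.1, because $\partial_s\log\alpha$ and $\partial_s\log H$ are bounded.

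Next, (5.8) gives $L_\pm z_\pm\ge-C$, so $z_\pm$ is bounded below on $[0,s_*)$. Suppose $Y$ were bounded. Then $\partial_xR_\pm$ would be bounded by (5.9). So would $\partial_x\log\alpha$, since $\partial_s\partial_x\log\alpha=m\,\partial_x\Omega$. This contradicts the continuation criterion of Section 3.2.

Hence $\liminf_{s\nearrow s_*}w=0$, and the second inequality in (7.2) gives
$$
w(0)\le\sqrt3\,m\,e^{C\delta}\,\frac{e^{3Ks_*}-1}{3K}.
$$
With Lemma 6.2, this is the lower bound in (4.1). Part 1 is proved.

### 7.3. Collapse of the characteristics

The linear system (5.7) has bounded coefficients. So $(M_\pm,\Phi_\pm)$ is bounded, stays away from $(0,0)$, and is uniformly Lipschitz in $s$ at fixed $\xi_\pm$. It therefore extends continuously to $s=s_*$ in eikonal coordinates.

One of the ratios $z_\pm=\Phi_\pm/M_\pm$ is unbounded, so $M_\pm(s_*,\xi_*)=0$ for some sign and some $\xi_*$. At that point $\Phi_\pm\neq0$, and in fact $\Phi_\pm>0$ because $z_\pm$ is bounded below. By (5.7), along the characteristic $\xi_\pm=\xi_*$,
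$$
\mu_\pm\asymp M_\pm\asymp s_*-s,\qquad z_\pm\asymp(s_*-s)^{-1}.
$$
Finally, conservation of $nu$ gives
$$
\nabla_\nu u^\nu=-H\,U\log n=-\frac{\sqrt\rho}2(z_++z_-)+\frac Hm\cosh\beta .
$$
The other ratio $z_\mp$ is bounded below. It is also $O((s_*-s)^{-1})$, since $Y'\ge cY^2$ for large $Y$. This proves part 3. Part 4 is Proposition A.1. ∎

### 7.4. Perturbations of FLRW

For the data (4.2), $\delta$ stays bounded and $\kappa(0)\asymp\epsilon$ as $\epsilon\to0$. So (4.1) gives $e^{s_*}\asymp\epsilon^{-1/(3K)}$.

By (3.2), $\partial_s\log H=-\frac32(1+K)+O(\eta)$. Lemma 7.1 then gives $H\asymp e^{-3(1+K)s/2}$. The proper time along a fluid line is
$$
\int_0^{s_*}\frac{ds}{H\cosh\beta}\asymp e^{3(1+K)s_*/2}\asymp\epsilon^{-(1+K)/(2K)}.
$$
This proves Corollary 4.2 on $\mathbb T^3$, and with it Theorem 1.2. The statement on $\mathbb R^3$ is proved in Appendix A.

## 8. The threshold on a fixed background

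We now prove Theorem 1.3. In this section, constants may depend on the data.

### 8.1. Equations

Set
$$
s=(1-\sigma)\log t,\qquad\alpha=(1-\sigma)e^{-s},\qquad\Omega=t^{3\sigma(1+K)}\rho,\qquad\gamma=\frac{(3K-1)\sigma}{(1-K)(1-\sigma)}.
$$
The $(t,x)$ part of the metric is $(1-\sigma)^{-2}t^2(-ds^2+\alpha^2dx^2)$. Let $\beta$ be the rapidity of the fluid, and define $U$, $N$, $X_\pm$, $L_\pm$, $V_\pm$, $R_\pm$, and $\mu_\pm$ as in Section 3. Formula (5.4) holds with $q=1$.

The Euler equations are
$$
\operatorname{div}\big(e^s\Omega^{\frac1{1+K}}U\big)=0,\qquad\operatorname{div}\big(e^{(1-2m\gamma)s}\Omega^{\frac K{1+K}}N\big)=0,\tag{8.1}
$$
or equivalently $X_\pm R_\pm=\pm2m\gamma\sinh\beta$. This time we take $\zeta=\frac{\log\Omega}{1+K}+\gamma s$. Then (5.3) holds with $\varphi=(\gamma-1)s$, and the calculations leading to (5.5) and (5.6) give
$$
\begin{aligned}
Q_\pm L_\pm&=\nabla^\perp(\beta\pm k\zeta)+\gamma\,\partial_s,\\
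\operatorname{div}X_\pm&=-mX_\mp\zeta-X_\pm\big((1-m\gamma)s+\tfrac12\log\Omega\big).
\end{aligned}
$$
Consequently,
$$
Q_\pm=\mp DR_\pm+\gamma,\qquad L_\pm(\mu_\pm Q_\pm)=-\gamma\mu_\pm,\tag{8.2}
$$
and $z_\pm=Q_\pm/(V_\pm\sqrt\Omega)$ satisfies
$$
L_\pm z_\pm=A_\pm z_\pm^2+(1-m\gamma)z_\pm-\frac\gamma{V_\pm\sqrt\Omega}.
$$

Define $y_\pm$ as in Section 5.2, with $\hat z(\Omega)=\gamma/\sqrt\Omega$. Then (5.9) holds, and at $\beta=0$ we have $\Pi_\pm=0$ and
$$
\sqrt\Omega\,P_\pm=m\gamma^2+(1-m\gamma)\gamma-\gamma=0,\qquad B_\pm=B_0:=1+m\gamma=\frac{2-3\sigma(1-K)}{2(1-\sigma)}.
$$
The hypothesis $K\ge1-\frac2{3\sigma}$ says exactly that $B_0\ge0$.

### 8.2. Blowup

Since $\ell=(1-\sigma)e^{-s}$ is integrable, (8.2) gives $\mathcal V\le C$ as in Proposition 6.1. The fluid starts at rest, so the second equation in (8.1) gives $\oint\Omega^{K/(1+K)}\sinh\beta\,dx=0$ at all times. Hence (3.3) and (6.1) hold. The first equation in (8.1) conserves $\oint\Omega^{1/(1+K)}\cosh\beta\,dx$. Together, these facts confine $(\Omega,\beta)$ to a compact subset of $(0,\infty)\times\mathbb R$.

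The proof of Lemma 6.2 now gives $Y\asymp\kappa$ and $\mathcal V\le C\ell Y$. In particular, $Y(0)>0$. Since $|B_\pm-B_0|+|P_\pm|\le C|\beta|$, the argument of Section 7.1 yields
$$
Y'\ge cY^2+(B_0-h)Y,\qquad h=C(\mathcal V+\ell).
$$
As in Lemma 7.1, $h$ is integrable. Integrating the inequality for $1/Y$ gives
$$
\frac1{Y(0)}\ge c\int_0^{s_*}e^{B_0s}\,ds .
$$
Since $B_0\ge0$, this forces $s_*<\infty$. The continuation argument of Section 7.2 shows that $\kappa$ is unbounded, while $\log\Omega$ and $\beta$ remain bounded. This is the asserted shock. ∎

## Appendix A. Causality and incompleteness

We use the existence and uniqueness of the MGHD [9]: every globally hyperbolic development of the data embeds in it. The same holds for developments of the data restricted to an open set. Below, $J^+$ and $J^-$ denote the causal future and past.

**Proposition A.1.** *In Theorem 4.1, if $\kappa(0)>0$, then the MGHD contains a future-incomplete timelike geodesic.*

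*Proof.* The slab $[0,s_*)\times\mathbb T^3$ is a globally hyperbolic future development, so it lies in the MGHD. We work in the totally geodesic surface $x_2=x_3=0$.

Since $\partial_s\log\alpha$ is bounded, $\alpha$ extends to a positive continuous function on $[0,s_*]\times\mathbb T$. Causal curves in the surface are graphs $x(s)$ with $\alpha|x'|\le1$. They are uniformly Lipschitz, so they have limits at $s_*$. Let $\chi$ be the characteristic from Theorem 4.1(3), and let $x_*$ be its limit.

For each $s<s_*$, the geodesics normal to $\{s=0\}$ define a continuous map $\mathbb T\to\mathbb T$ of degree one. These maps converge uniformly as $s\nearrow s_*$, so their limit is onto. Hence one such geodesic, $\Gamma$, has limit $x_*$. Its length in the slab is at most $s_*\sup H^{-1}<\infty$.

Suppose $\Gamma$ were future complete. Then its portion in the slab would have a future endpoint $p$ in the MGHD. Since $\beta$ is bounded and $K<1$, we have $\sup\alpha|\chi'|<1$. Lift $\chi$ and $\Gamma$ to $\mathbb R$ with the same limit, and fix $s_1<s_*$. For $s_2$ close to $s_*$, uniform continuity of $\alpha$ shows that
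$$
x(s)=\chi(s)+\frac{s-s_1}{s_2-s_1}\big(\Gamma(s_2)-\chi(s_2)\big),\qquad s_1\le s\le s_2,
$$
is timelike. It joins $\chi(s_1)$ to $\Gamma(s_2)$.

Thus all of $\chi$ lies in $J^+(\chi(0))\cap J^-(p)$, which is compact by global hyperbolicity. But the smooth function $\nabla_\nu u^\nu$ is unbounded on $\chi$, a contradiction. ∎

*Proof of Corollary 4.2 on $\mathbb R^3$.* Lift the data (4.2) to $\mathbb R^3$ and keep the flat spatial metric. In the second fundamental form, replace $f$ by $\phi(\cdot/r)f$. Here $r\ge1$, and $\phi\in C_c^\infty(\mathbb R^3)$ equals $1$ on the unit ball.

Define the energy and momentum densities by the constraint equations. They differ from those of FLRW by $O(\epsilon)$ in every $C^j$, uniformly in $r$. By the inverse function theorem, they determine $(\rho,u)$ with the same bounds. The resulting data agree with (4.2) on the ball of radius $r$, and with FLRW outside a compact set.

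The coordinate speed of light is bounded on the lifted slab. So for $r=r(\epsilon)$ large, all the curves used in Proposition A.1 lie in the domain of dependence of the ball. That proof therefore applies to the new data. ∎

## References

1. L. Abbrescia, J. Speck, D. Yu, *Two global stability theorems for small-data 3D compressible Euler solutions*, arXiv:2609.08158.
2. J. Anderson, S. Chaturvedi, C. Graham, *Shock formation in 1D conservation laws I: Inviscid structure*, arXiv:2506.17148.
3. A. P. Barnes, P. G. LeFloch, B. G. Schmidt, J. M. Stewart, *The Glimm scheme for perfect fluids on plane-symmetric Gowdy spacetimes*, Class. Quantum Grav. 21 (2004).
4. B. K. Berger, P. T. Chruściel, J. Isenberg, V. Moncrief, *Global foliations of vacuum spacetimes with $T^2$ isometry*, Ann. Physics 260 (1997).
5. G. Chen, R. Young, Q. Zhang, *Shock formation in the compressible Euler equations and related systems*, J. Hyperbolic Differ. Equ. 10 (2013).
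6. D. Christodoulou, *The Formation of Shocks in 3-Dimensional Fluids*, EMS, 2007.
7. D. Fajman, M. Maliborski, M. Ofner, T. Oliynyk, Z. Wyatt, *Phase transition between shock formation and stability in cosmological fluids*, preprint, 2024.
8. D. Fajman, M. Ofner, T. Oliynyk, Z. Wyatt, *Stability of fluids in spacetimes with decelerated expansion*, preprint, 2025.
9. Y. Choquet-Bruhat, R. Geroch, *Global aspects of the Cauchy problem in general relativity*, Comm. Math. Phys. 14 (1969). For fluid sources, see Y. Choquet-Bruhat, *General Relativity and the Einstein Equations*, Oxford, 2009.
10. G. Chen, Y. Hu, Y. Shen, *Structurally stable singularities and Lipschitz stable optimal transport metrics for the compressible Euler equations*, arXiv:2609.13943.
11. F. John, *Formation of singularities in one-dimensional nonlinear wave propagation*, Comm. Pure Appl. Math. 27 (1974).
12. J. B. Keller, L. Ting, *Periodic vibrations of systems governed by nonlinear partial differential equations*, Comm. Pure Appl. Math. 19 (1966).
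13. P. D. Lax, *Development of singularities of solutions of nonlinear hyperbolic partial differential equations*, J. Math. Phys. 5 (1964).
14. P. G. LeFloch, A. D. Rendall, *A global foliation of Einstein–Euler spacetimes with Gowdy-symmetry on $T^3$*, Arch. Ration. Mech. Anal. 201 (2011).
15. C. Lübbe, J. A. Valiente Kroon, *A conformal approach for the analysis of the non-linear stability of radiation cosmologies*, Ann. Physics 328 (2013).
16. A. Majda, *Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables*, Springer, 1984.
17. E. Marshall, *Instability of slowly expanding FLRW spacetimes*, Class. Quantum Grav. 42 (2025).
18. T. Nishida, *Global solution for an initial boundary value problem of a quasilinear hyperbolic system*, Proc. Japan Acad. 44 (1968).
19. U.-L. Pen, N. Turok, *Shocks in the early universe*, Phys. Rev. Lett. 117 (2016).
20. A. D. Rendall, F. Ståhl, *Shock waves in plane symmetric spacetimes*, Comm. Partial Differential Equations 33 (2008).
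21. I. Rodnianski, J. Speck, *The nonlinear future stability of the FLRW family of solutions to the irrotational Euler–Einstein system with a positive cosmological constant*, J. Eur. Math. Soc. 15 (2013).
22. J. Smoller, B. Temple, *Global solutions of the relativistic Euler equations*, Comm. Math. Phys. 156 (1993).
23. J. Speck, *The nonlinear future stability of the FLRW family of solutions to the Euler–Einstein system with a positive cosmological constant*, Selecta Math. 18 (2012).
24. J. Speck, *The stabilizing effect of spacetime expansion on relativistic fluids with sharp results for the radiation equation of state*, Arch. Ration. Mech. Anal. 210 (2013).
25. M. Taylor, *Future stability of expanding spatially homogeneous FLRW solutions of the spherically symmetric Einstein–massless Vlasov system with spatial topology $\mathbb R^3$*, J. Math. Phys. 65 (2024).
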